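\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\eps{\epsilon}
\def\cE{{\mathcal E}}
\def\cI{{\mathcal I}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cW{{\mathcal W}}
\def\cY{{\mathcal Y}}
\def\pax{{\mathbf u}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Global solutions for capillary interfaces]{Global solutions for the two-fluid interface problem with surface tension in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Vortex sheets, surface tension, modified energies, wave packet testing}

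\begin{abstract}
We study two irrotational ideal fluids which fill the plane and are separated by an interface with surface tension, in the absence of gravity. For every ratio of densities, we prove that small localized perturbations of the flat interface at rest exist for all time, decay like $t^{-1/2}$, and scatter after a logarithmic phase correction. Equal densities give the classical vortex sheet with surface tension. The case in which one density vanishes is due to Ifrim-Tataru and Ionescu-Pusateri. The proof builds on the approach of Ai-Avadanei to SQG fronts.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The two-fluid interface problem concerns two incompressible, inviscid, irrotational fluids with densities $\rho^\pm\ge0$, which occupy the regions $\Omega^\pm(t)=\{\pm(y-\eta(t,x))>0\}$ of the plane. Their velocity potentials $\Phi^\pm$ are harmonic, with $\nabla\Phi^\pm\in L^2$. On the interface they satisfy
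\begin{equation}\label{euler}
\begin{gathered}
\eta_t=\Phi^\pm_y-\eta_x\Phi^\pm_x,\\
\rho^-\big(\Phi^-_t+\tfrac12|\nabla\Phi^-|^2\big)-\rho^+\big(\Phi^+_t+\tfrac12|\nabla\Phi^+|^2\big)=\partial_x(\eta_x/J),\qquad J=\sqrt{1+\eta_x^2}.
\end{gathered}
\end{equation}
We have normalized the surface tension and $\rho^++\rho^-$ to $1$. The remaining parameter is the Atwood number $A=\rho^--\rho^+\in[-1,1]$. For $A=\pm1$ we obtain capillary water waves. For $A=0$ we obtain the vortex sheet with surface tension, and in that case gravity would not change the equations.

The system is Hamiltonian \cite{BB,CG}. Let $\phi^\pm$ be the traces of $\Phi^\pm$. The canonical variables are $\eta$ and $\psi=\rho^-\phi^--\rho^+\phi^+$, and the energy is
\[
\cE=\frac12\sum_\pm\rho^\pm\int_{\Omega^\pm}|\nabla\Phi^\pm|^2+\int(J-1)\,dx .
\]
In terms of $U=|D|\eta+i|D|^{1/2}\psi$, the problem reads
\begin{equation}\label{eq}
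U_t=\cL\nabla\cE(U),\qquad U(0)=U_0,\qquad \cL=-i|D|^{3/2},
\end{equation}
where the gradient refers to $\la f,g\ra=\re\int f\bar g$. The symmetry $U\mapsto U(\lambda^{3/2}t,\lambda x)$ has the generator $S=\frac32t\partial_t+x\partial_x$.

\medskip

When both densities are positive, the jump in tangential velocity causes the Kelvin-Helmholtz instability. Without surface tension the problem is ill-posed, although special analytic data lead to global solutions \cite{DR,CO}. Surface tension restores local well-posedness. This was shown in various settings by Iguchi-Tanaka-Tani \cite{ITT}, Ambrose \cite{Am}, Cheng-Coutand-Shkoller \cite{CCS} and Shatah-Zeng \cite{SZ}. Lannes \cite{La} found a stability criterion which extends the time of existence. Murgante-Roulley-Scrobogna \cite{MRS} proved almost global existence near circular vortex sheets. For large data, the computations of Hou-Lowengrub-Shelley \cite{HLS} indicate that the interface can pinch in finite time.

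For a single fluid, global capillary waves with small localized data were constructed by Germain-Masmoudi-Shatah \cite{GMS} in three dimensions, and by Ifrim-Tataru \cite{ITcap} and Ionescu-Pusateri \cite{IP} in two; see also the survey \cite{IPsurvey}. The two-dimensional proofs use, respectively, holomorphic coordinates for the fluid domain and the paralinearization of its Dirichlet-Neumann operator. To our knowledge, the corresponding question for two fluids has been open for every $|A|<1$.

The purpose of this article is to answer that question. In particular, we
\begin{itemize}
\item prove global existence and sharp decay, uniformly in $A\in[-1,1]$,
\item describe the solutions as $t\to\infty$, and
\item derive the energy estimates from one bound on the Taylor coefficients of $\cE$, with no change of coordinates.
\end{itemize}

Our starting point is the work of Ai-Avadanei \cite{AA} on the SQG front equation. They analyze the nonlinearity through its difference quotients, and they reduce the equation and its linearization to a common linear flow. They cancel the derivative loss in that flow by weighting the energy with powers of $J^{-1}$. The estimate for the linearized equation then controls the scaling derivative, and the wave packet testing of Ifrim-Tataru \cite{ITnls} gives the decay.

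We follow this scheme, but there is a new difficulty. For $A\ne0$ the equation \eqref{eq} is quadratic, so the energies need normal form corrections in the sense of \cite{Sh,HITW}, and such corrections may lose derivatives. We use the Hessian of $\cE$ as the basic energy and apply it to time derivatives of $U$; related devices appear in the local theories of \cite{BG,RT}. For this energy the correction turns out to have order $-1$. Only the curvature term can then cause a loss, and a weight of the type used in \cite{AA} removes it.

\medskip

With $f_\lambda$, $\lambda\in2^{\mathbb Z}$, denoting the Littlewood-Paley pieces of $f$, we set
\[
\|f\|_{X^s}=\big\||D|^{-7/8}\la D\ra^{s+7/8}f\big\|_{L^2},\qquad
\|f\|_{Y^m}=\sum_\lambda(\lambda^{-1/2}+\lambda^m)\|f_\lambda\|_{L^\infty},
\]
\[
Y=Y^3,\qquad \|f\|_{\cW}=\int(|\xi|^{-1/2}+|\xi|^3)|\hat f(\xi)|\,d\xi .
\]
Thus $\|f\|_Y\lesssim\|f\|_{\cW}\lesssim\|f\|_{X^4}$. We first need the local theory in these spaces.

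\begin{theorem}\label{t:lwp}
There is $\eps_*>0$ with the following property. If $\|U_0\|_{\cW}\le\eps_*$ and $\|U_0\|_{X^{12}}\le R_0$, then \eqref{eq} has a unique solution in $L^\infty([0,T];X^{12})\cap C([0,T];X^{11})$, where $T=T(R_0)>0$. If also $U_0\in X^{15}$, then $U\in L^\infty([0,T];X^{15})\cap C([0,T];X^{14})$.
\end{theorem}

The next theorem is the main result. All constants in it are independent of $A$.

\begin{theorem}\label{t:gwp}
There is $\eps_0>0$ such that, for all $A\in[-1,1]$ and all data with
\begin{equation}\label{data}
\|U_0\|_{X^{12}}+\|x\partial_xU_0\|_{X^0}\le\eps\le\eps_0,
\end{equation}
the solution of \eqref{eq} is global, and for $t\ge0$
\[
\|U(t)\|_{X^{12}}+\|SU(t)\|_{X^0}\lesssim\eps\la t\ra^{C\eps^2},\qquad
\|U(t)\|_Y\lesssim\eps\la t\ra^{-1/2}.
\]
\end{theorem}

The asymptotics are given in Theorem~\ref{t:scat}. The $Y$ norm controls $\eta_x$ and $\psi$ in $W^{3,\infty}$. Condition \eqref{data} holds whenever $\la x\ra\eta_0$ and $\la x\ra\psi_0$ are small in $H^{13}$, with no moment condition. For $A=\pm1$ we claim only a different proof, and \cite{IP} allows more general behavior at low frequencies. Gravity with unequal densities is not covered.

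\medskip

Section~\ref{s:notation} sets up the multilinear estimates. In Section~\ref{s:expansion} we expand the energy and study the linearized equation. Section~\ref{s:energy} contains the modified energies, and Section~\ref{s:lwp} the proof of Theorem~\ref{t:lwp}. Theorem~\ref{t:gwp} is proved in Section~\ref{s:gwp}, and modified scattering in Section~\ref{s:scattering}.

\section{Notation and preliminaries}\label{s:notation}

The Fourier transform is unitary, and $H$ is the multiplier $-i\sgn\xi$. The projection $P_\lambda$ has an even symbol $p_\lambda$ supported in $\lambda/2\le|\xi|\le2\lambda$. We write $f^+=f$, $f^-=\bar f$ and $\omega(\xi)=|\xi|^{3/2}$. Multilinearity is always over $\R$.

\subsection{Multilinear operators}
We work with operators
\[
T(f_1,\dots,f_n)(x)=\sum_{\iota\in\{\pm\}^n}(2\pi)^{-n/2}\int m_\iota(\xi)\prod_{j=1}^n\widehat{f_j^{\iota_j}}(\xi_j)e^{ix\xi_j}\,d\xi,
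\]
which we identify with the forms $\la T(f_1,\dots,f_n),f_0\ra$. Much as in \cite{IP}, let $S^\infty$ be the algebra of symbols $\int e^{-iy\cdot\xi}d\cK(y)$, normed by the total variation of $\cK$. Such a symbol defines the operator $\int\prod f_j(x-y_j)\,d\cK(y)$. Linear substitutions in $\xi$ do not increase the norm. For an output frequency $\nu$ and input frequencies $\lambda_j$, put
\[
[T]=\sum_\iota\Big\|m_\iota(\xi)\,p_\nu(\xi_1+\dots+\xi_n)\prod_jp_{\lambda_j}(\xi_j)\Big\|_{S^\infty}.
\]
We use three facts.
\begin{itemize}
\item Each dyadic block of $T$ obeys H\"older's inequality with constant $[T]$.
\item $[T]=0$ if one of the $n+1$ frequencies exceeds $4n$ times the largest of the others.
\item If $T'$ is inserted in a slot of $T$, the bracket of the result is $\lesssim\sum[T][T']$, where the sum runs over the intermediate dyadic frequency.
\end{itemize}
The two largest input frequencies are denoted by $\lambda_{(1)}\ge\lambda_{(2)}$. Powers of $n$ are absorbed into $C^n$.

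\begin{lemma}\label{l:sum}
Let $T$ be $n$-linear, $n\ge2$.

a) If $[T]\le1$ and $2\le m\le3$, then $\|\cL T(f_1,\dots,f_n)\|_{Y^{m-3/2}}\le C^n\prod\|f_j\|_{Y^m}$.

b) If $[T]\le1$ and $\|V'\|_{X^0}\le1$, then
\[
|\la T(V,f_2,\dots,f_n),V'\ra|+\|\cL T(V,f_2,\dots,f_n)\|_{X^{-3/2}}\le C^n\|V\|_{X^0}\prod_{j\ge2}\|f_j\|_{Y^1}.
\]
If also $[T]\le(\lambda_{(2)}/\lambda_{(1)})^{1/2}$ whenever $\lambda_1>16n\max_{j\ge2}\lambda_j$, then $X^{-3/2}$ may be replaced by $X^{-1}$.

c) If $[T]\le\nu^{3/2}\lambda_{(1)}^{r-3/2}\la\lambda_{(2)}\ra^{3/2}$ with $r\ge3/2$, then for $s\ge-1$
\[
\|T(U,\dots,U)\|_{X^s}\le C_{r,s}^n\|U\|_Y^{n-1}\|U\|_{X^{s+r}}.
\]
\end{lemma}

\begin{proof}
Part a) follows from $\sum_{\nu\le4n\lambda_{(1)}}(\nu+\nu^m)\lesssim n^3\la\lambda_{(1)}\ra^m$.

For b), fix $\lambda_2,\dots,\lambda_n$, place these inputs in $L^\infty$, and let $\Lambda=\max(1,\lambda_2,\dots,\lambda_n)$. If $\lambda_1>16n\Lambda$, then $\nu\approx\lambda_1$ and the blocks are almost orthogonal. They contribute $O(1)$, or $O(\Lambda^{1/2})$ in the last assertion. Otherwise $\nu,\lambda_1\lesssim n\Lambda$. The sums over $\nu,\lambda_1\le1$ are geometric, with factors $\lambda_1^{7/8}$ and $\nu^{7/8}$ or $\nu^{5/8}$. The remaining sums cost at most $(n\Lambda)^{1/2}\log^2(n\Lambda)\lesssim n\Lambda$, and the $Y^1$ norms absorb $\Lambda$.

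For c), place the input of highest frequency $\lambda$ in $L^2$ and the others in $L^\infty$. For $\nu\ge1$, apply Schur's test to the kernel $(\nu/\lambda)^{s+3/2}1_{\nu\le4n\lambda}$. For $\nu\le1$, sum $\nu^{5/8}\lambda^{r-3/2}\|U_\lambda\|_{L^2}$ directly.
\end{proof}

\subsection{Classical estimates}
If $q$ is a classical symbol of order $-1$, then
\begin{equation}\label{comm}
\|[|D|^{3/2},\theta]f\|_{H^{-1/2}}+\|[q(D),\theta]f\|_{H^2}\lesssim\|\theta\|_{W^{3,\infty}}\|f\|_{L^2},
\end{equation}
with a constant depending on finitely many seminorms of $q$. Indeed, commuting with the paraproduct $T_\theta$ gains one derivative, and $\theta-T_\theta$ maps $H^s$ to $H^{s+1}$ for $|s|\le3/2$; see \cite{Me}.

For $v=x/t$, let $\xi_v=\frac49v|v|$, so that $\omega'(\xi_v)=v$. Define
\[
\Gamma(t,x)=\frac{e^{i(x\xi_v-t\omega(\xi_v)-\pi/4)}}{\sqrt{t\omega''(\xi_v)}}
=\frac{2|\xi_v|^{1/4}}{\sqrt{3t}}\exp\Big(\frac{4i|x|^3}{27t^2}-\frac{i\pi}4\Big).
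\]

\begin{lemma}\label{l:disp}
If $\hat f$ is supported in $\lambda/2\le|\xi|\le2\lambda$ and $t>0$, then
\begin{align*}
\|e^{t\cL}f\|_{L^\infty}&\lesssim t^{-1/2}\lambda^{1/4}\|\hat f\|_{L^2}^{1/2}\|\partial_\xi\hat f\|_{L^2}^{1/2},\\
|e^{t\cL}f(x)-\Gamma(t,x)\hat f(\xi_v)|&\lesssim t^{-3/4}\lambda^{3/8}\|\partial_\xi\hat f\|_{L^2}.
\end{align*}
\end{lemma}

\begin{proof}
Rescale to $\lambda=1$. The first bound follows from van der Corput's lemma and $\|f\|_{L^1}^2\lesssim\|f\|_{L^2}\|xf\|_{L^2}$. The second is trivial for $t\le1$. For $t\ge1$ write $\hat f=\hat f(\xi_v)\chi+r$, where $\chi\in C_c^\infty(\R\setminus\{0\})$ equals $1$ on the support of $\hat f$. Stationary phase applies to the first term. The second satisfies $|r(\xi)|\le|\xi-\xi_v|^{1/2}\|r'\|_{L^2}$, and on its support the derivative of the phase has size $\gtrsim t\min(1,|\xi-\xi_v|)$. We estimate it directly for $|\xi-\xi_v|\le t^{-1/2}$, and integrate by parts once elsewhere. Both parts are $O(t^{-3/4}\|r'\|_{L^2})$.
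\end{proof}

\subsection{Difference quotients}
Let $\Delta_y\eta(x)=(\eta(x)-\eta(x-y))/y$. For $a_j=\partial_x\eta_j$ define
\[
I_n(a_1,\dots,a_n;\sigma)(x)=\frac1\pi\int\prod_{j=1}^n\Delta_y\eta_j(x)\,\sigma(x-y)\,dy,\qquad n\ge1 .
\]
If $\eta_j\in\dot H^{1/2}$ and $a_j\in L^\infty$, this is a Hilbert-Schmidt operator in $\sigma$.

\begin{lemma}\label{l:In}
Let $\lambda_0$ be the frequency of $\sigma$, and let $\lambda_*$ be the largest frequency of the $a_j$. Then $[I_n]\le C^n/\lambda_*$, and $[I_n]=0$ unless $\lambda_0,\nu\lesssim n\lambda_*$.
\end{lemma}

\begin{proof}
Consider first the symbol of the $n$-th Calder\'on commutator,
\[
c_n(\xi_0;\xi)=\frac1\pi\int_0^\infty\frac{e(y)-e(-y)}y\,dy=-i\int_{[0,1]^n}\sgn(\xi_0+s\cdot\xi)\,ds,
\]
where $e(y)=e^{-iy\xi_0}\prod_j\int_0^1e^{-isy\xi_j}ds$. We claim that its $S^\infty$ norm is at most $C^{n+1}$ once $\xi_0,\dots,\xi_n$ are dyadically localized. If $n=0$ or $\lambda_0>8n\lambda_*$, it equals $-i\sgn\xi_0$. Otherwise, the localized symbols $e(y)$ and $e'(y)$ have norms at most $C^n/(\lambda_*|y|)$ and $C^n\lambda_*$. Integration in $y$ proves the claim. Since $c_n(\xi_0;\xi)=-c_n(-\xi_0-\sum\xi_j;\xi)$, the claim remains true if the output frequency is localized instead of $\xi_0$.

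Now suppose that $\lambda_1=\lambda_*$. The symbol of $I_n$ is
\begin{equation}\label{Isymbol}
\frac{c_{n-1}(\xi_0;\xi_2,\dots,\xi_n)-c_{n-1}(\xi_0+\xi_1;\xi_2,\dots,\xi_n)}{i\xi_1}.
\end{equation}
The two versions of the claim bound the two terms. The numerator vanishes when $|\xi_0|>\sum_{j\ge1}|\xi_j|$, which gives the support property.
\end{proof}

\section{The expansion of the energy and the linearized equation}\label{s:expansion}

From now on we write $\cY=\|U\|_Y$, and assume that $\cY$ is smaller than an absolute constant. All series below then converge by Lemma~\ref{l:sum}.

We briefly recall why \eqref{euler} and \eqref{eq} agree. Let $w=\Phi^\pm_y-\eta_x\Phi^\pm_x$ be the common normal flux. By Green's formula the kinetic energy is $\frac12\int\psi w$, so the velocities are determined by $(\eta,\psi)$. The variation of the kinetic energy is
\[
\int w\,\delta\psi+\int\Big[\rho^-\big(\tfrac12|\nabla\Phi^-|^2-w\Phi_y^-\big)-\rho^+\big(\tfrac12|\nabla\Phi^+|^2-w\Phi_y^+\big)\Big]\delta\eta .
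\]
Since $\phi_t^\pm=\Phi_t^\pm+\eta_t\Phi_y^\pm$, the system \eqref{euler} becomes $\eta_t=\delta\cE/\delta\psi$, $\psi_t=-\delta\cE/\delta\eta$. This is \eqref{eq}.

\begin{proposition}\label{p:expand}
We have $\nabla\cE(U)=U+\sum_{n\ge2}G_n(U,\dots,U)$. The operators $G_n$ are symmetric, their symbols are homogeneous of degree $0$, and $[G_n]\le C^n$. The part which comes from the kinetic energy satisfies
\begin{equation}\label{kin}
[G_n^{kin}]\le C^n(\lambda_{(2)}/\lambda_{(1)})^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $a=\eta_x=-H\re U$ and $z(x)=x+i\eta(x)$. We look for the velocity in the form
\[
(\Phi^\pm_x-i\Phi^\pm_y)(\zeta)=\frac1{\pi i}\int\frac{\sigma(x')}{\zeta-z(x')}\,dx'
\]
with $\sigma$ real. Define real operators $\cI^e,\cI^o$ by
\[
(\cI^e+i\cI^o)\sigma=\frac1\pi\int\log(1+i\Delta_y\eta)\,\sigma(x-y)\,dy=-\sum_{n\ge1}\frac{(-i)^n}nI_n(a,\dots,a;\sigma).
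\]
The Plemelj formulas give
\[
w=H\sigma+\partial_x\cI^e\sigma,\qquad \phi_x^\mp=\pm\sigma+\partial_x\cI^o\sigma,\qquad \psi_x=(1+A\partial_x\cI^o)\sigma .
\]
By Lemma~\ref{l:In}, $\partial_x\cI^o$ has norm $O(\cY)$ on $\dot B^0_{2,1}$. So a Neumann series gives $\sigma\in\dot B^0_{2,1}\subset L^2$. The traces $\phi^\mp=\pm(\psi-A\cI^o\sigma)+\cI^o\sigma$ lie in $H^1$, and we have found the potentials of finite energy. The kinetic energy is therefore
\begin{equation}\label{K}
\frac12\big\||D|^{1/2}\psi\big\|_{L^2}^2-\frac12\int\psi_x\,(\cI^e-AH\cI^o)(1+A\partial_x\cI^o)^{-1}\psi_x\,dx .
\end{equation}

The part of degree $n\ge1$ in $a$ consists of at most $2^n$ terms, with bounded coefficients, of the form
\[
\int\psi_x\,H^eI_{n_1}\partial_xI_{n_2}\cdots\partial_xI_{n_l}\psi_x\,dx,\qquad e\in\{0,1\},\quad \sum n_i=n .
\]
Let $\Lambda_i$ be the largest frequency of $a$ in $I_{n_i}$, and let $\Lambda=\max\Lambda_i$. The frequency between two consecutive factors is $\lesssim\min(n_i\Lambda_i,n_{i+1}\Lambda_{i+1})$. Summing over these frequencies, we bound the bracket of the composition by
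\[
C^n\prod_{i<l}\min(n_i\Lambda_i,n_{i+1}\Lambda_{i+1})\prod_{i\le l}\Lambda_i^{-1}\le C^n\Lambda^{-1}\prod_in_i\le(2C)^n\Lambda^{-1}.
\]
The frequencies $\lambda',\lambda''$ of the two copies of $\psi$ are $\lesssim n\Lambda$. As a form in $U$, the term thus has bracket at most
\[
C^n(\lambda'\lambda'')^{1/2}\Lambda^{-1}\le C_1^n\Big(\frac{\min(\lambda',\lambda'',\Lambda)}{\max(\lambda',\lambda'',\Lambda)}\Big)^{1/2}.
\]
The denominator is the largest of all the frequencies, and the numerator is at most the third largest. Whichever slot is taken as the output, \eqref{kin} follows.

The length $\int(J-1)$ is a power series in $a$, with brackets bounded by $C^n$. Homogeneity is clear from \eqref{Isymbol}.
\end{proof}

Set $N=U_t-\cL U=\cL\sum_{n\ge2}G_n(U,\dots,U)$. Lemma~\ref{l:sum} gives
\begin{equation}\label{N}
\|N\|_{Y^{3/2}}\lesssim\cY^2,\qquad\|U_t\|_{Y^{3/2}}\lesssim\cY,\qquad\|N\|_{X^s}\lesssim\cY\|U\|_{X^{s+3/2}}\quad(0\le s\le14).
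\end{equation}
We write $h=\cE'''(0)$, so that $h(f_1,f_2,f_3)=2\la G_2(f_1,f_2),f_3\ra$.

\subsection{The linearized equation}
All the energy estimates will be reduced to the flow
\begin{equation}\label{lin}
V_t=\cL\cE''(U)V+R .
\end{equation}
We only consider solutions in $C_tX^{3/2}\cap C^1_tX^0$.

\begin{corollary}\label{c:lin}
We have
\begin{gather}
|\cE''(U)[V,V']-\la V,V'\ra|\lesssim\cY\|V\|_{X^0}\|V'\|_{X^0},\label{hess}\\
\big\|\cL\big(\cE''(U)V-J^{-3}\re V-i\im V\big)\big\|_{X^{-1}}\lesssim\cY\|V\|_{X^0}.\label{principal}
\end{gather}
If $U$ solves \eqref{eq} and $V$ solves \eqref{lin}, then
\begin{equation}\label{basic}
\frac d{dt}\cE''(U)[V,V]=h(\cL U,V,V)+2\cE''(U)[V,R]+O(\cY^2\|V\|_{X^0}^2),
\end{equation}
and $|h(\cL U,V,V')|\lesssim\cY\|V\|_{X^0}\|V'\|_{X^0}$.
\end{corollary}

\begin{proof}
The first and last bounds follow from Lemma~\ref{l:sum}b). The nonlinear kinetic part of \eqref{principal} is covered by \eqref{kin}. The Hessian of the length is $V\mapsto-H(J^{-3}H\re V)$. Its difference from $J^{-3}\re V$ has symbols which vanish when the frequency of $V$ exceeds the sum of the others. So the last assertion of Lemma~\ref{l:sum}b) applies to both parts.

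Since $\cL$ is skew, $\la\cE''V,\cL\cE''V\ra=0$. The left side of \eqref{basic} thus equals $\cE'''(U)[U_t,V,V]+2\cE''(U)[V,R]$. We conclude with \eqref{N} and Lemma~\ref{l:sum}b).
\end{proof}

Time derivatives of $U$ solve \eqref{lin} without loss of regularity. To leading order, $\partial_t^8$ acts as $J^{-12}|D|^{12}$, which is the weighted derivative used in \cite{AA}.

\begin{lemma}\label{l:dt}
Let $2\le k\le10$, and let $U$ be a sufficiently regular solution. Then
\begin{equation}\label{dtk}
\|\partial_t^kU-\cL^kU\|_{X^0}\lesssim\cY\|U\|_{X^{3k/2}}.
\end{equation}
The function $\partial_t^kU$ solves \eqref{lin} with $R=R'+R''$, where
\[
R'=\sum_{j=1}^{k-1}\binom kj\cL G_2(\cL^jU,\cL^{k-j}U),\qquad
\cY\|R'\|_{X^0}+\|R''\|_{X^0}\lesssim\cY^2\|U\|_{X^{3k/2}}.
\]
The function $\partial_x^{12}U$ solves \eqref{lin} with $\|R\|_{X^{-1}}\lesssim\cY\|U\|_{X^{12}}$.
\end{lemma}

\begin{proof}
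We claim that for $1\le j\le10$, $\partial_t^jU$ is a series of $n$-linear expressions in $U$, with linear term $\cL^jU$ and brackets at most $C^n\nu^{3/2}\lambda_{(1)}^{3(j-1)/2}$. For $j=1$ this is Proposition~\ref{p:expand}.

For the inductive step, apply $\partial_t^j$ to \eqref{eq}. This produces the terms
\begin{equation}\label{leibniz}
\cL G_l(\partial_t^{j_1}U,\dots,\partial_t^{j_l}U),\qquad\sum j_i=j .
\end{equation}
Expand each slot with $j_i\ge1$, and sum over its output frequency. That slot then contributes $\Lambda_i^{3j_i/2}$, where $\Lambda_i$ is its largest input frequency. The number of terms of total degree $n$ is polynomial in $n$. This proves the claim, and \eqref{dtk} follows from Lemma~\ref{l:sum}c).

For $j=k$, the source $R$ consists of the terms \eqref{leibniz} in which at least two $j_i$ are nonzero. One of these two slots has $\Lambda_i\le\lambda_{(2)}$. The brackets of $R$ are therefore at most $C^n\nu^{3/2}\lambda_{(1)}^{3(k-1)/2}\lambda_{(2)}^{3/2}$. The quadratic part is $R'$, and Lemma~\ref{l:sum}c) gives both bounds. For $\partial_x^{12}U$, the Leibniz rule gives brackets at most $C^n\nu^{3/2}\lambda_{(1)}^{11}\lambda_{(2)}$, and we use the same lemma with $s=-1$.
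\end{proof}

\subsection{The normal form}
The lines $\xi_j=0$ cut the plane $\xi_1+\xi_2+\xi_3=0$ into six sectors. In each of them two frequencies have the same sign; call their absolute values $\alpha,\beta$. Let $\lambda_j=|\xi_j|$, $\mu=\min\lambda_j$ and $\lambda=\max\lambda_j$. We say that a trilinear form is \emph{regular of size} $\mathsf s(\lambda_1,\lambda_2,\lambda_3)$ if its symbols satisfy
\[
|(\alpha\partial_\alpha)^j(\beta\partial_\beta)^lm_\iota|\lesssim_{j,l}\mathsf s
\]
in every sector. Its bracket is then $O(\mathsf s)$.

By \eqref{K}, the cubic part of $\cE$ is $\frac A2\int\eta(\psi_x^2-(|D|\psi)^2)$. In each sector the symbols of $h$ are thus constant multiples of $\sqrt{\alpha\beta}/(\alpha+\beta)$. Hence $h$ is regular of size $(\mu/\lambda)^{1/2}$.

Let $\Omega_\iota=\sum_j\iota_j\omega(\xi_j)$. Up to sign, this is the sum of
\[
(\alpha+\beta)^{3/2}-\alpha^{3/2}-\beta^{3/2}=\frac34\alpha\beta\int_0^1\!\!\int_0^1(s\alpha+r\beta)^{-1/2}\,ds\,dr\approx\mu\lambda^{1/2}
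\]
and of some of the terms $2\alpha^{3/2}$, $2\beta^{3/2}$. Each of these positive functions bounds its own derivatives under $\alpha\partial_\alpha$ and $\beta\partial_\beta$. So $1/\Omega_\iota$ is regular of size $\mu^{-1}\lambda^{-1/2}$.

Given a real form $c$ with symbols $m_\iota$, let $c^\sharp$ be the real form with symbols $im_\iota/\Omega_\iota$. It satisfies
\begin{equation}\label{homol}
c^\sharp(\cL f_1,f_2,f_3)+c^\sharp(f_1,\cL f_2,f_3)+c^\sharp(f_1,f_2,\cL f_3)=c(f_1,f_2,f_3).
\end{equation}
Define $B$ by $\la B(f,g),f'\ra=h^\sharp(f,g,\cL f')$. This operator is symmetric, commutes with dilations, and satisfies
\begin{equation}\label{B}
B(\cL f,g)+B(f,\cL g)-\cL B(f,g)=-2\cL G_2(f,g),\qquad[B]\lesssim\nu(\lambda_1\lambda_2)^{-1/2}.
\end{equation}
Summing this bracket as in parts a), b) and c) of Lemma~\ref{l:sum}, respectively, we get
\begin{equation}\label{Best}
\begin{aligned}
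\|B(f,g)\|_{Y^m}&\lesssim\|f\|_{Y^{m+1/2}}\|g\|_{Y^0}+\|f\|_{Y^0}\|g\|_{Y^{m+1/2}},&&m\ge0,\\
\|B(f,V)\|_{X^{s-1/2}}&\lesssim\|f\|_{Y^1}\|V\|_{X^s},&&s\in\{0,-\tfrac32\},\\
\|B(f,g)\|_{X^s}&\lesssim\|f\|_{X^{s+1/2}}\|g\|_{Y^0}+\|f\|_{Y^0}\|g\|_{X^{s+1/2}},&&s\ge0 .
\end{aligned}
\end{equation}
Here the weight $\lambda^{-1/2}$ in $Y^m$ absorbs the singularity of an input placed in $L^\infty$. At low frequencies, an input in $X^s$ leaves the summable factor $\lambda^{3/8}$, and an output in $X^s$ leaves $\nu^{1/8}$.

By \eqref{B}, the variable $Z=U+\frac12B(U,U)$ solves
\begin{equation}\label{Z}
Z_t-\cL Z=Q:=\cL\sum_{n\ge3}G_n(U,\dots,U)+B(U,N).
\end{equation}
From \eqref{N}, \eqref{Best} and Lemma~\ref{l:sum}c),
\begin{equation}\label{Zest}
\|Z-U\|_{X^{11}}\lesssim\cY\|U\|_{X^{12}},\qquad\|Z-U\|_{Y^2}\lesssim\cY^2,\qquad\|Q\|_{X^0}\lesssim\cY^2\|U\|_{X^{12}}.
\end{equation}

\section{Energy estimates}\label{s:energy}

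In this section $U\in C_tX^{14}$ solves \eqref{eq}. We construct energies whose growth rate is $\cY^2$. The main step is to remove a cubic term such as the one in \eqref{basic}. The plain correction $c^\sharp(U,V,V)$ loses half a derivative, because of the coefficient $J^{-3}$ in \eqref{principal}. We therefore evaluate it on the weighted variable
\[
\tilde V=V+P_{>1}(\theta\re V),\qquad\theta=J^{-3/2}-1 .
\]

\begin{lemma}\label{l:corr}
Let $c$ be regular of size $\lambda_1^{3/2}(\mu/\lambda)^{1/2}$ and symmetric in its last two arguments. If $V$ solves \eqref{lin}, then $|c^\sharp(U,\tilde V,\tilde V)|\lesssim\cY\|V\|_{X^0}^2$ and
\[
\Big|\frac d{dt}c^\sharp(U,\tilde V,\tilde V)-c(U,V,V)\Big|\lesssim\cY^2\|V\|_{X^0}^2+\cY\|V\|_{X^0}\|R\|_{X^{-1}}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the equation for $\tilde V$.} We have $\|\theta\|_{W^{3,\infty}}+\|\theta_t\|_{L^\infty}\lesssim\cY^2$, and so $\|\tilde V-V\|_{X^0}\lesssim\cY^2\|V\|_{X^0}$. Write $V=p+ir$. Let $\equiv$ denote equality up to terms whose $X^{-1}$ norm is $O(\cY\|V\|_{X^0}+\|R\|_{X^{-1}})$. By \eqref{principal},
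\[
V_t\equiv\cL\big((1+\theta)^2p+ir\big),\qquad p_t\equiv|D|^{3/2}r .
\]
By \eqref{comm}, $\partial_tP_{>1}(\theta p)\equiv P_{>1}(\theta|D|^{3/2}r)\equiv\cL(i\theta r)$. Adding the two equations gives
\begin{equation}\label{tildeV}
\tilde V_t\equiv\cL\big((1+\theta)(V+\theta p)\big)\equiv\cL\tilde V+\cL(\theta\tilde V).
\end{equation}

\emph{Step 2: bounds for the forms.} The form $c^\sharp$ is regular of size $\lambda_1(\lambda_2\lambda_3)^{-1/2}$. Split $c=c_{hi}+c_{lo}$, where
\[
c_{hi}(f,g,g')=\sum_{\lambda_1}c\big(f_{\lambda_1},P_{>2^{10}\la\lambda_1\ra}g,P_{>2^{10}\la\lambda_1\ra}g'\big).
\]
The identity \eqref{homol} holds for each part. In $c_{hi}$ we have $\lambda_2\approx\lambda_3\gg\la\lambda_1\ra$, and in $c_{lo}$ we have $\lambda_2,\lambda_3\lesssim\la\lambda_1\ra$. Dyadic summation gives
\begin{equation}\label{cest}
\begin{aligned}
|c_{hi}(f,g,g')|+|c_{lo}(f,g,g')|&\lesssim\|f\|_{Y^{3/2}}\|g\|_{L^2}\|g'\|_{L^2},\\
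|c^\sharp_{hi}(f,g,g')|&\lesssim\|f\|_{Y^1}\|g\|_{L^2}\|g'\|_{H^{-1}},\\
|c^\sharp_{lo}(f,g,g')|&\lesssim\|f\|_{Y^{s+1/2}}\|g\|_{X^0}\|g'\|_{X^{-s}},\qquad s\in\{1,\tfrac32\}.
\end{aligned}
\end{equation}
This proves the first assertion.

Now differentiate $c^\sharp(U,\tilde V,\tilde V)$, using \eqref{N} and \eqref{tildeV}. By \eqref{homol}, the linear terms give $c(U,\tilde V,\tilde V)=c(U,V,V)+O(\cY^3\|V\|_{X^0}^2)$. The bounds \eqref{cest} cover $c^\sharp(N,\tilde V,\tilde V)$ and the errors in \eqref{tildeV}. They also cover $c^\sharp_{lo}(U,\tilde V,\cL(\theta\tilde V))$, since $\cL$ maps $L^2$ to $X^{-3/2}$. Only $2c^\sharp_{hi}(U,\tilde V,\cL(\theta\tilde V))$ remains.

\emph{Step 3: the cancellation.} Define a symmetric operator $\mathsf b$ by $\la\mathsf bg,g'\ra=c^\sharp_{hi}(U,g,g')$. Take the inverse Fourier transform of the localized symbols in $\xi_1$. This expresses $\mathsf bg$ as a sum, over $\lambda_1$ and over signs, of terms
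\[
\int U_{\lambda_1}^\pm(\cdot-y)\,q_y(D)g^\pm\,dy,\qquad|\partial_\xi^lq_y(\xi)|\lesssim_l\lambda_1^2\la\lambda_1y\ra^{-2}\la\xi\ra^{-1-l}.
\]
Since $\theta$ is real, \eqref{comm} gives
\[
\|[\theta,\mathsf b]\|_{L^2\to H^2}\lesssim\cY^2\sum_{\lambda_1}\lambda_1\la\lambda_1\ra^2\|U_{\lambda_1}\|_{L^\infty}\lesssim\cY^3 .
\]
For $g=\tilde V$, the symmetry of $\mathsf b$ yields
\[
2\la\mathsf bg,\cL(\theta g)\ra=\big(\la\mathsf bg,\cL(\theta g)\ra+\la\mathsf b\cL g,\theta g\ra\big)+\la\mathsf bg,[\cL,\theta]g\ra+\la[\theta,\mathsf b]g,\cL g\ra .
\]
By \eqref{homol}, the sum in parentheses equals $c_{hi}(U,g,\theta g)-c^\sharp_{hi}(\cL U,g,\theta g)$. By \eqref{comm} and \eqref{cest}, every term on the right is now $O(\cY^3\|g\|_{L^2}^2)$.
\end{proof}

\begin{proposition}\label{p:linear}
There is an energy $E^{lin}\approx\|V\|_{X^0}^2$ such that solutions of \eqref{lin} satisfy
\[
\frac d{dt}E^{lin}\lesssim\cY^2\|V\|_{X^0}^2+\|R\|_{X^0}\|V\|_{X^0}.
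\]
\end{proposition}

\begin{proof}
Take $c(f,g,g')=h(\cL f,g,g')$, and set
\[
E^{lin}=\cE''(U)[V,V]-c^\sharp(U,\tilde V,\tilde V)+\|V+B(U,V)\|_{X^{-2}}^2 .
\]
This equals $\|V\|_{L^2}^2+\|V\|_{X^{-2}}^2+O(\cY\|V\|_{X^0}^2)$, which proves the equivalence. The derivative of the first two terms is bounded by \eqref{basic} and Lemma~\ref{l:corr}. For the last term, \eqref{B} gives
\[
(\partial_t-\cL)(V+B(U,V))=\cL\sum_{n\ge3}nG_n(V,U,\dots,U)+R+B(N,V)+B(U,V_t-\cL V).
\]
By Lemma~\ref{l:sum}b), \eqref{N} and \eqref{Best}, the right side is $O(\cY^2\|V\|_{X^0}+\|R\|_{X^0})$ in $X^{-2}$.
\end{proof}

\begin{proposition}\label{p:high}
There is an energy $E\approx\|U\|_{X^{12}}^2$ such that $\frac d{dt}E\lesssim\cY^2E$.
\end{proposition}

\begin{proof}
By \eqref{hess}, \eqref{basic} and Lemma~\ref{l:dt}, the derivative of $\cE''(U)[\partial_t^8U,\partial_t^8U]$ is
\[
h(\cL U,\cL^8U,\cL^8U)-\sum_{j=1}^7\binom8jh(\cL^jU,\cL^{8-j}U,\cL^9U)+O(\cY^2\|U\|_{X^{12}}^2).
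\]
Each cubic term contains $17$ factors $\cL$, with at least one on every input. So the symmetrized symbols $m_\iota$ of the cubic part are regular of size $\mu^{3/2}\lambda^{24}(\mu/\lambda)^{1/2}$. Let $c$ be the form with symbols
\[
\frac{3m_\iota}{(\xi_1\xi_2)^{12}+(\xi_1\xi_3)^{12}+(\xi_2\xi_3)^{12}}.
\]
The denominator is $\approx\lambda^{24}$, so $c$ satisfies the hypotheses of Lemma~\ref{l:corr}. By symmetry, the cubic part equals $c(U,V,V)$ with $V=\partial_x^{12}U$. Set
\[
E=\cE''(U)[\partial_t^8U,\partial_t^8U]-c^\sharp(U,\tilde V,\tilde V)+\|Z\|_{X^0}^2 .
\]
The equivalence follows from \eqref{hess}, \eqref{dtk} and \eqref{Zest}. The growth bound follows from Lemma~\ref{l:corr}, the last part of Lemma~\ref{l:dt}, and \eqref{Z}--\eqref{Zest}.
\end{proof}

\section{Local well-posedness}\label{s:lwp}

We now prove Theorem~\ref{t:lwp}, beginning with a difference estimate. Suppose that $U^1,U^2$ are small in $Y$ and solve \eqref{eq} up to errors $e_1,e_2$, with $\partial_tU^j$ bounded in $Y^1$. Then $V=U^1-U^2$ satisfies
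\[
V_t=\cL\mathcal MV+e_1-e_2,\qquad\mathcal M=\int_0^1\cE''(U^2+sV)\,ds .
\]
The quantity $\mathcal M[V,V]+\|V\|_{X^{-3/2}}^2$ is equivalent to $\|V\|_{X^0}^2$. We differentiate it as in Corollary~\ref{c:lin} and use Lemma~\ref{l:sum}b). On bounded time intervals this gives
\begin{equation}\label{diff}
\|V\|_{L^\infty_tX^0}\lesssim\|V(0)\|_{X^0}+\|e_1-e_2\|_{L^1_tX^0}.
\end{equation}
Uniqueness follows, since smallness in $Y$ persists for a short time by continuity.

For existence, let $\Pi$ be the sharp projection to $|\xi|\le\Lambda$. Consider the ordinary differential equation
\[
U_t=\Pi\cL\nabla\cE(U),\qquad U(0)=\Pi U_0,
\]
in $\Pi X^{12}$. The operator $\Pi\cL$ is skew, but its symbol is not locally in $S^\infty$. We therefore replace the $S^\infty$ norm in the brackets by the supremum norm, and $\|f_\lambda\|_{L^\infty}$ by $\|\hat f_\lambda\|_{L^1}$. Young's inequality then takes the place of H\"older's. With these changes, Lemmas~\ref{l:sum} and \ref{l:dt} and the bounds \eqref{N}, \eqref{hess}, \eqref{basic} hold uniformly in $\Lambda$, with $\|U\|_{\cW}$ in place of $\cY$.

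While $\|U\|_{\cW}\le2\eps_*$, it follows that for $k=8,10$
\[
E_k:=\cE''(U)[\partial_t^kU,\partial_t^kU]+\|U\|_{X^0}^2\approx\|U\|_{X^{3k/2}}^2,\qquad\frac d{dt}E_k\lesssim E_k .
\]
For $t\le1$ we then have $\|U_t\|_{\cW}\lesssim\|U_t\|_{X^4}\lesssim R_0$. Hence the bound $\|U\|_{\cW}\le2\eps_*$ persists up to a time $T(R_0)$ independent of $\Lambda$.

These functions solve \eqref{eq} with an error $O(\Lambda^{-10}R_0)$ in $X^0$. By \eqref{diff} they converge in $C_tX^0$ as $\Lambda\to\infty$. The uniform bounds and interpolation show that the limit is a solution with the stated regularity. \qed

\section{Global well-posedness}\label{s:gwp}

\subsection{Notation}
Fix absolute constants $0<\delta\ll\kappa\ll\kappa_1\ll1$, choosing $\kappa_1$ first. Constants $C$ in exponents do not depend on them. The profile of the normal form variable is $F=e^{-t\cL}Z$.

\subsection{Overview of the proof}
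We first take $U_0\in X^{15}$. We assume that the solution exists on $[0,T_*)$ and satisfies
\begin{equation}\label{boot}
\cY(t)\le M\eps\la t\ra^{-1/2}.
\end{equation}
Here $M$ is large, and $\eps$ is small enough that $M^2\eps\le1$ and $CM^2\eps^2\le\delta$. Implicit constants are independent of $M$. Our aim is to show that
\begin{equation}\label{goal}
\la t\ra^{1/2}\cY(t)+\|U(t)\|_{\cW}\lesssim\eps .
\end{equation}
The energy estimates give the decay up to a factor $t^\delta$. This suffices at frequencies outside $[t^{-\kappa},t^\kappa]$. At the remaining frequencies we test $Z$ against wave packets.

\subsection{Energy estimates}
We claim that
\begin{equation}\label{energy}
\|U\|_{X^{12}}+\|SU\|_{X^0}+\|SZ\|_{X^{-1/2}}\lesssim\eps\la t\ra^{CM^2\eps^2}\le\eps\la t\ra^\delta .
\end{equation}
The first term is bounded by Proposition~\ref{p:high}.

For the others, let $U^s(t,x)=U(e^{3s/2}t,e^sx)$, which is also a solution, and put $V^s=(U^s-U)/s$. Then $\|V^s(0)\|_{X^0}\lesssim\eps$. By Taylor's formula, $V^s$ solves \eqref{lin} with
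\[
R=s\int_0^1(1-r)\,\cL\,\cE'''(U+rsV^s)[V^s,V^s,\cdot\,]\,dr .
\]
Place the copy of $V^s$ with the lower frequency in $L^2$, and all other inputs in $Y$. The highest input frequency is then measured in $Y$, which absorbs $\cL$. Hence $\|R\|_{X^0}\lesssim\|U^s-U\|_Y\|V^s\|_{X^0}$. As $s\to0$, the first factor tends to zero locally uniformly in $t$, and $V^s\to SU$ in distributions. Proposition~\ref{p:linear} and Gr\"onwall's inequality now bound $SU$. The corresponding quotient for $Z$ is $V^s+\frac12B(U+U^s,V^s)$, so \eqref{Best} bounds $SZ$.

\subsection{Vector field bounds}
Let $t\ge1$. By \eqref{Z}, for $\xi\ne0$,
\[
\widehat{SZ}-\tfrac32t\hat Q=-e^{-it\omega}\partial_\xi(\xi\hat F).
\]
Since $t\cY^2\lesssim1$, the bounds \eqref{Zest} and \eqref{energy} give
\begin{equation}\label{Fbound}
\|\hat F_\lambda\|_{L^2}\lesssim\eps t^\delta\min(\lambda^{7/8},\lambda^{-11}),\qquad
\|\partial_\xi\hat F_\lambda\|_{L^2}\lesssim\eps t^\delta\min(\lambda^{-1/8},\lambda^{-1/2}).
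\end{equation}
In particular, $\hat F$ is continuous for $\xi\ne0$, and
\begin{equation}\label{Fcrude}
|\hat F(t,\xi)|\lesssim\eps t^\delta\min(|\xi|^{3/8},|\xi|^{-5}).
\end{equation}
Lemma~\ref{l:disp} yields
\begin{equation}\label{Zcrude}
(\lambda^{-1/2}+\lambda^3)\|Z_\lambda\|_{L^\infty}\lesssim\eps t^{-1/2+\delta}\min(\lambda,\lambda^{-1})^{1/8}.
\end{equation}

\subsection{Wave packets}
Fix $T\ge1$ and $\xi_0$ with $T^{-\kappa}\le|\xi_0|\le T^\kappa$. Let $t\in[T,2T]$ with $t<T_*$. Choose a real bump function $\chi$, supported in $[-\frac1{100},\frac1{100}]$, with integral $1$. We use the exact linear solution
\[
\hat\pax(t,\xi)=e^{-it\omega(\xi)}\ell^{-1}\chi\Big(\frac{\xi-\xi_0}\ell\Big),\qquad\ell=T^{-1/2}|\xi_0| .
\]
Put $d(t,x)=\la T^{-1/2}(x-t\omega'(\xi_0))\ra$. After the substitution $\xi=\xi_0+\ell s$, the nonlinear part of the phase has $s$-derivatives of size $O(|\xi_0|^{3/2})$. Three integrations by parts give
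\begin{equation}\label{pax}
|\pax|\lesssim T^{C\kappa}d^{-3},\qquad\|d\,\pax\|_{L^1_x}\lesssim T^{1/2+C\kappa}.
\end{equation}
Define $\gamma(t)=\int Z\bar\pax\,dx$. This is an average of $\hat F$ on the scale $\ell$. By \eqref{Fbound} and \eqref{Z},
\begin{equation}\label{gamma}
|\gamma(t)-\hat F(t,\xi_0)|\lesssim\eps T^{-1/4+C\kappa},\qquad\dot\gamma=\int Q\bar\pax\,dx .
\end{equation}

\subsection{Bounds for $Q$}
Let $Q_3$ be the symmetric trilinear operator with
\[
Q_3(U,U,U)=\cL G_3(U,U,U)+B(U,\cL G_2(U,U)),
\]
and let $q_\iota$ be its symbols. By Lemma~\ref{l:sum}a) and \eqref{Best},
\begin{equation}\label{Q3}
\|Q_3(f_1,f_2,f_3)\|_{L^\infty}\lesssim\prod\|f_j\|_{Y^2},\qquad\|Q-Q_3(U,U,U)\|_{L^\infty}\lesssim\cY^4 .
\end{equation}
For dyadic $K\ge2$, put $\chi_K=\sum_{1/K\le\lambda\le K}p_\lambda$.

\begin{lemma}\label{l:Q}
a) There are measures $\cK_\iota$ such that
\[
q_\iota(\xi)\,\chi_K(\xi_1+\xi_2+\xi_3)\prod_j\chi_K(\xi_j)=\int e^{-iy\cdot\xi}d\cK_\iota(y),\qquad\int\la y\ra^{1/2}d|\cK_\iota|\lesssim K^C .
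\]

b) There is a real constant $c_A$, bounded uniformly in $A$, such that for $\xi\ne0$
\[
\sum_{\iota_1+\iota_2+\iota_3=1}q_\iota(\iota_1\xi,\iota_2\xi,\iota_3\xi)=\tfrac34ic_A|\xi|^{3/2}.
\]
\end{lemma}

\begin{proof}
a) By \eqref{K}, the quartic part of $\cE$ is a combination of
\[
\int a^4,\qquad\int\psi_xI_2\psi_x,\qquad\int\psi_xHI_1\partial_xI_1\psi_x .
\]
We compute these symbols from \eqref{Isymbol}, using $c_0=-i\sgn\xi_0$ and $c_1(\xi_0;\xi)=-i(|\xi_0+\xi|-|\xi_0|)/\xi$. After localization, the symbols of $\cL G_3$ are sums of terms $m$ and $|\zeta|m$. Here $\zeta=\xi_i+\xi_j$, and $m$ is smooth, with derivatives bounded by powers of $K$.

In $B(U,\cL G_2(U,U))$, let $\zeta$ be the intermediate frequency. The outer factor is regular of size $O(K^C|\zeta|^{-1/2})$, and the inner factor is regular of size $O(|\zeta|^{3/2})$.

Decompose each nonsmooth term into dyadic pieces $|\zeta|\approx\varrho\lesssim K$. Use $\zeta$ and two input frequencies as coordinates. Each piece has size $K^C\varrho$. A derivative in $\zeta$ costs $K^C/\varrho$, and the other derivatives cost $K^C$. So its kernel has weighted norm $O(K^C\varrho^{1/2})$, and we can sum over $\varrho$.

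b) By a), the symbols are continuous at the points in question. The energy is invariant under $U\mapsto U(-\cdot)$ and under $U\mapsto\bar U$. The operator $\cL$ commutes with the first map and anticommutes with the second. Since \eqref{homol} determines $h^\sharp$, the operator $B$ commutes with both. So $Q_3$ commutes with the first and anticommutes with the second. This means that
\[
q_\iota(-\xi)=q_\iota(\xi),\qquad\overline{q_\iota(-\xi)}=-q_\iota(\xi).
\]
Thus $q_\iota$ is even and purely imaginary. It is also homogeneous of degree $3/2$.
\end{proof}

\subsection{The asymptotic equation for $\gamma$}

\begin{proposition}\label{p:ode}
For $T$, $\xi_0$ and $t$ as above,
\[
\dot\gamma=ic_A\xi_0^2\,t^{-1}|\hat F(t,\xi_0)|^2\gamma+O(\eps T^{-1-\kappa_1/10}).
\]
\end{proposition}

\begin{proof}
Choose a dyadic $K\in[2T^{\kappa_1},4T^{\kappa_1}]$, and set $Z'=\chi_K(D)Z$ and $Z''=\chi_{2K}(D)Z$. By \eqref{Zest} and \eqref{Zcrude}, $\|U-Z'\|_{Y^2}\lesssim\eps T^{-1/2+\delta-\kappa_1/8}$. By \eqref{Q3} and \eqref{pax}, replacing $Q$ by $Q_3(Z',Z',Z')$ in \eqref{gamma} therefore costs $O(\eps T^{-1+C\kappa-\kappa_1/8})$. This is acceptable. Since $\chi_K=1$ on the support of $\hat\pax$, we are left with
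\begin{equation}\label{main}
\sum_\iota\iint\prod_{j=1}^3(Z'')^{\iota_j}(x-y_j)\,\bar\pax(x)\,d\cK_\iota(y)\,dx .
\end{equation}

For a Lipschitz multiplier $m$ supported in $\frac1{4K}\le|\xi|\le4K$, Lemma~\ref{l:disp} and \eqref{Fbound} give
\begin{equation}\label{mZ}
m(D)Z(t,x)=\Gamma(t,x)\,m(\xi_v)\hat F(t,\xi_v)+O\big(\eps T^{-3/4+C\kappa_1}\|m\|_{W^{1,\infty}}\big).
\end{equation}
When $\xi_v$ lies in this support, $|\xi_v-\xi_0|\lesssim T^{-1/2+C\kappa_1}d$.

Let $Z^*=\chi^*(D/\xi_0)Z$, where $\chi^*$ is supported in $[0.9,1.1]$ and equals $1$ on $[0.99,1.01]$. Apply \eqref{mZ} with
\[
m(\xi)=e^{-iy\xi}\chi_{2K}(\xi)-e^{-iy\xi_0}\chi^*(\xi/\xi_0),
\]
which vanishes at $\xi_0$. We find $|m(D)Z|\lesssim\eps T^{-3/4+C\kappa_1}\la y\ra d$. By \eqref{Zcrude}, we also have $|Z''|+|Z^*|\lesssim\eps T^{-1/2+\delta}$. The geometric mean of the two bounds gives
\begin{equation}\label{shift}
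|Z''(x-y)-e^{-iy\xi_0}Z^*(x)|\lesssim\eps T^{-5/8+C\kappa_1}\la y\ra^{1/2}d .
\end{equation}
Next apply \eqref{mZ} with $m=\chi^*(\cdot/\xi_0)$. Using the $C^{1/2}$ bound for $\hat F$ contained in \eqref{Fbound}, we get
\begin{equation}\label{modulus}
|Z^*(x)|^2=\frac{4|\xi_0|^{1/2}}{3t}|\hat F(t,\xi_0)|^2+O(\eps^2T^{-5/4+C\kappa_1}d).
\end{equation}

By \eqref{shift}, Lemma~\ref{l:Q}a) and \eqref{pax}, the expression \eqref{main} equals
\[
\sum_\iota\Big(\int e^{-i\xi_0\iota\cdot y}d\cK_\iota(y)\Big)\int\prod_j(Z^*)^{\iota_j}\,\bar\pax\,dx+O(\eps^3T^{-9/8+C\kappa_1}).
\]
The product has Fourier support in $|\xi/\xi_0-\sum\iota_j|\le0.3$. So only the terms with $\sum\iota_j=1$ survive. By Lemma~\ref{l:Q}b), they add up to
\[
\tfrac34ic_A|\xi_0|^{3/2}\int|Z^*|^2Z^*\bar\pax\,dx .
\]
It remains to insert \eqref{modulus} and to note that $\int Z^*\bar\pax\,dx=\gamma$.
\end{proof}

\subsection{Closing the bootstrap argument}
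Define
\[
\Theta(t,\xi)=c_A\xi^2\int_1^t|\hat F(s,\xi)|^2\frac{ds}s,\qquad T_\xi=\max(|\xi|,|\xi|^{-1})^{1/\kappa}.
\]
Since $\Theta$ is real, Proposition~\ref{p:ode} and \eqref{gamma} show that $e^{-i\Theta}\hat F(\cdot,\xi)$ varies by $O(\eps T^{-\kappa_1/10})$ on $[T,2T]$ whenever $T\ge T_\xi$. Summing over dyadic intervals,
\begin{equation}\label{cauchy}
\big|e^{-i\Theta}\hat F(t_2,\xi)-e^{-i\Theta}\hat F(t_1,\xi)\big|\lesssim\eps t_1^{-\kappa_1/10},\qquad T_\xi\le t_1\le t_2<T_* .
\end{equation}
We use \eqref{Fcrude} up to time $T_\xi$ and \eqref{cauchy} afterwards. As $\delta\le\kappa/16$ and $\kappa_1\ge50\kappa$, this gives
\begin{equation}\label{Fsharp}
|\hat F(t,\xi)|\lesssim\eps\min(|\xi|^{5/16},|\xi|^{-9/2}),\qquad1\le t<T_* .
\end{equation}

For $t^{-\kappa}\le\lambda\le t^\kappa$, the second part of Lemma~\ref{l:disp} now yields
\[
(\lambda^{-1/2}+\lambda^3)\|Z_\lambda\|_{L^\infty}\lesssim\eps t^{-1/2}\min(\lambda,\lambda^{-1})^{1/16}+\eps t^{-3/4+C\kappa}.
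\]
The other frequencies are summed with \eqref{Zcrude}. Hence $\|Z\|_Y\lesssim\eps t^{-1/2}$. From \eqref{Fsharp} we also get $\|Z\|_{\cW}\lesssim\eps$.

To return to $U$, we use \eqref{Best} and \eqref{Zest}:
\[
\|U-Z\|_Y\lesssim\cY\|U\|_{Y^{7/2}}\lesssim\cY\big(\cY\|U\|_{X^{12}}\big)^{1/2},\qquad\|U-Z\|_{\cW}\lesssim\cY\|U\|_{X^{12}}.
\]
Since $\cY\|U\|_{X^{12}}\lesssim\eps$, this proves \eqref{goal} for $t\ge1$. For $t\le1$ it follows from \eqref{energy}.

Now fix $M$ to be twice the constant in \eqref{goal}. If $T_*<\infty$, then \eqref{goal}, \eqref{energy} and Theorem~\ref{t:lwp} extend the solution and the bound \eqref{boot} beyond $T_*$. So the solution is global.

For general data, we apply this result to $P_{\le\Lambda}U_0$, which satisfies \eqref{data} with $C\eps$ in place of $\eps$. By \eqref{diff}, the solutions converge in $X^0$ locally uniformly in time. All the bounds pass to the limit, and Theorem~\ref{t:gwp} is proved. \qed

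\section{Modified scattering}\label{s:scattering}

We finally describe the large time behavior of these solutions.

\begin{theorem}\label{t:scat}
For each solution in Theorem~\ref{t:gwp} there is a function $W$, with $|W(\xi)|\lesssim\eps\min(|\xi|^{5/16},|\xi|^{-9/2})$, such that for $t\ge1$, $x\in\R$ and $v=x/t$,
\[
U(t,x)=\Gamma(t,x)\,W(\xi_v)\,e^{ic_A\xi_v^2|W(\xi_v)|^2\log t}+O(\eps t^{-1/2-\delta}).
\]
\end{theorem}

\begin{proof}
By \eqref{cauchy}, $e^{-i\Theta}\hat F(t,\xi)$ has a limit $W_0(\xi)$, which obeys \eqref{Fsharp}. For $t\ge T_\xi$ the rate of convergence is $\eps t^{-\kappa_1/10}$. Consequently
\[
\xi^2\big||\hat F|^2-|W_0|^2\big|\lesssim\eps^2t^{-\kappa_1/10},\qquad
\Theta=c_A\xi^2|W_0|^2\log t+\Theta_\infty(\xi)+O(\eps^2t^{-\kappa_1/10})
\]
for a real function $\Theta_\infty$. With $W=e^{i\Theta_\infty}W_0$, we obtain
\begin{equation}\label{Flimit}
\hat F(t,\xi)=W(\xi)e^{ic_A\xi^2|W(\xi)|^2\log t}+O(\eps t^{-\kappa_1/10}),\qquad t\ge T_\xi .
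\end{equation}

Apply Lemma~\ref{l:disp} at the frequencies $t^{-\kappa}\le\lambda\le t^\kappa$, and use \eqref{Zcrude} and \eqref{Fsharp} at the others. Since $|U-Z|\lesssim\eps^2/t$, we get
\[
U(t,x)=\Gamma(t,x)\hat F(t,\xi_v)+O(\eps t^{-1/2-\delta}).
\]
If $t\ge T_{\xi_v}$, we insert \eqref{Flimit}. Otherwise, \eqref{Fsharp} shows that both $\Gamma\hat F(t,\xi_v)$ and $\Gamma W(\xi_v)$ are $O(\eps t^{-1/2-\kappa/2})$.
\end{proof}

\end{document}
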